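\documentclass{amsart}
\usepackage{amsmath, amssymb, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\begin{document}

\title{Strange attractors in Nicholson's blowflies equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nicholson's blowflies equation, rank one map, SRB measure, homoclinic tangency}

\begin{abstract}
We prove that Nicholson's blowflies equation
$\dot x(t)=-x(t)+p\,x(t-\tau)e^{-x(t-\tau)}$ is chaotic. For every
sufficiently large delay $\tau$, there is a positive-measure set of values of
$p$ for which the equation has a strange attractor with SRB measures, and hence
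also horseshoes. The proof treats the equation as a system that kicks itself
and then relaxes, and it uses the theory of rank one maps. It is not
computer-assisted.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Kicks followed by long relaxation are known to create strange attractors in
forced systems. The purpose of this paper is to show that the same mechanism
operates in a classical autonomous delay equation. The equation is
\begin{equation}\label{e:nich}
\dot x(t)=-x(t)+p\,f(x(t-\tau)),\qquad f(x)=xe^{-x}.
\end{equation}
Gurney, Blythe, and Nisbet~\cite{GBN} introduced it in 1980 to explain the
irregular oscillations in Nicholson's laboratory populations of blowflies;
see~\cite{BBI} for a survey. Simulations have long displayed chaotic solutions,
but a proof has been missing. The problem is recorded as open in~\cite{BKS} and,
in May 2026, in~\cite{BGV}. We solve it, and we show in addition that the chaos
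is observable: it takes place on an attractor and is described by SRB measures.

Our starting point is Ott's analysis of periodically-kicked spiral
sinks~\cite{Ott}, which rests on the rank one theory of Wang and
Young~\cite{WY01, WY03, WY08}. There, a long relaxation reduces the dynamics to
a one-dimensional map, and the parameters are used to steer the critical orbits
of that map onto repelling sets. In~\eqref{e:nich} the delayed feedback
supplies the kicks. When $p$ is large, each passage of $x$ through values of
order one produces a tall pulse one delay later. During the pulse the feedback
is switched off and $x$ decays freely. We proceed in four steps.
\begin{enumerate}[(1)]
\item Follow the solution through a cycle of five delay intervals. For large
$\tau$ this gives an explicit planar map, close to a one-dimensional map with
one critical point.
\item Choose $p$ so that the critical value is sent to a repelling fixed point.
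This is the Misiurewicz condition.
\item Verify parameter transversality and nondegeneracy. This yields a
quadratic homoclinic tangency for~\eqref{e:nich}.
\item Let orbits relax near the fixed point for a long time. The resulting
return maps have attracting invariant surfaces and a singular limit to which
rank one theory applies.
\end{enumerate}
The last step is needed because the fold found in the first step is very flat.
Its curvature is of order $e^{-c\tau^2}$, so all estimates there must be
relative to this scale.

Chaos has been proved for scalar delay equations with specially constructed
feedback by an der Heiden and Walther~\cite{HW}, Hale and Lin~\cite{HL}, and
Lani-Wayda~\cite{LW}, among others; see~\cite{Wal} and the discussion of more
recent horseshoe results in~\cite{BGV}. Those results do not
cover~\eqref{e:nich}, and they do not produce SRB measures. For unimodal
feedback of Mackey--Glass type, periodic orbits are constructed
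in~\cite{BKV, BKS, SZ}.

Several of our tools are borrowed. Reducing a delay equation with a large
parameter to a map between pulses is an established technique~\cite{GK}. The
passage from a homoclinic tangency to a strange attractor is due to Mora and
Viana~\cite{MV} and builds on~\cite{BC, PT}; SRB measures for the H\'enon family
were constructed in~\cite{BY}. Caby~\cite{Caby} has recently used a tangency to
obtain SRB measures for R\"ossler systems. Finite-dimensional versions of the
theory beyond the plane appear in~\cite{Via, Tur}, and Lu, Wang, and
Young~\cite{LWY} apply rank one theory to a parabolic equation through a planar
reduction.

Our theorem concerns large delays and a thin set of values of $p$. The
attractors are small, and we do not claim that they attract all positive
solutions. We say nothing about the parameter values fitted to experiments.

Section~\ref{s:res} contains the main theorem. In Section~\ref{s:mis} we define
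the planar map and locate its Misiurewicz parameter. Section~\ref{s:r1t}
collects the dynamical tools, and Section~\ref{s:proof} proves the theorem.

\section{Nicholson's blowflies equation}\label{s:res}

The equation $\dot N=-\delta N+\beta N(t-r)e^{-aN(t-r)}$ becomes~\eqref{e:nich}
after scaling, with $p=\beta/\delta$ and $\tau=\delta r$. We center solution
segments at their midpoints. Thus~\eqref{e:nich} generates a semiflow $S_t$ on
the positive functions in $\mathcal C=C([-\tau/2,\tau/2])$.

The theorem refers to three properties of an embedding of a rectangle into
itself: a positive Lyapunov exponent almost everywhere \textbf{(SA1)}, SRB
measures whose basins have full measure \textbf{(SA2)}, and the central limit
theorem with exponential decay of correlations \textbf{(SA3)}. They are stated
in full in Section~\ref{s:r1t}.

\begin{theorem}\label{t:main}
There exists $\tau_0$ such that for every $\tau\geqs\tau_0$ there is a set
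$\Delta(\tau)$ of positive Lebesgue measure, consisting of values
\[
p=\Big(\frac34+o(1)\Big)\frac{e^{\tau}}{\tau^3\log\tau}\qquad(\tau\to\infty),
\]
for which the following hold.
\begin{enumerate}[(1)]
\item The semiflow has a $C^3$ return map $\mathcal R:\mathcal U\to\mathcal U$,
where $\mathcal U$ is a nonempty open subset of an affine hyperplane in
$\mathcal C$ and consists of positive functions. The set $\mathcal U$ contains a
$C^3$ embedded rectangle $\mathcal S$ that $\mathcal R$ embeds into itself, and
$\mathcal R|_{\mathcal S}$ has a strange attractor with properties
\textup{\textbf{(SA1)}--\textbf{(SA3)}}.
\item There is a $C^1$ submersion $\pi:\mathcal U\to\mathcal S$ that commutes
with $\mathcal R$, and $\|\mathcal R^n\varphi-\mathcal R^n\pi\varphi\|\to0$
exponentially for all $\varphi\in\mathcal U$. On every $C^1$ surface in
$\mathcal U$ transverse to the fibers of $\pi$, Lebesgue almost every $\varphi$
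satisfies
\[
\limsup_{t\to\infty}\frac1t\log\|DS_t(\varphi)\|>0,
\]
and its orbit is equidistributed with respect to the suspension of one of the
SRB measures.
\item The map $\mathcal R$ has a horseshoe. In particular, \eqref{e:nich} has
positive topological entropy and infinitely many periodic solutions.
\end{enumerate}
\end{theorem}

We use the following conventions. Set
\[
L=\log\tau,\qquad P=\log p,\qquad q=pe^{-\tau}=\frac{c}{\tau^3L},\qquad
\frac35\leqs c\leqs1 .
\]
Then $P=\tau+O(L)$. The letter $C$ denotes constants independent of $\tau$, and
$\tO(y)$ means $O(L^Cy)$. A quantity is {\bfseries\itshape tempered} if it is
$O(\tau^C)$. It is {\bfseries\itshape negligible}, written $\negl$, if it is
$O(\tau^{-n})$ for every $n$. Suppose that a map is negligible and that its
derivatives through order $k+1$ are tempered. Then its derivatives through order
$k$ are negligible at distance at least $\tau^{-C}$ from the boundary of its
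domain. This follows from $\|Dg\|\leqs2\|g\|/r+r\|D^2g\|$, and we call it
{\bfseries\itshape interpolation}.

\section{Locating a Misiurewicz point}\label{s:mis}

\subsection{The reduced map}

We first explain where the formulas come from; Section~\ref{s:proof} justifies
this description. On a delay interval with local time $s$, put $u=e^{-s}$. A
profile $x(u)$ is followed on the next interval by a multiple of $u$ plus the
front $pu\int_u^\infty f(x(v))v^{-2}\,dv$. In our cycle, the parts of six
consecutive profiles that produce feedback are
\begin{gather*}
x_0=uV,\qquad x_1=\gamma e^{-\tau}u+F,\qquad x_2=A+F_2,\\
x_3=qb_1u+F_3,\qquad x_4=\varrho u/\tau+F,\qquad x_5=(\nu+H)u/\tau .
\end{gather*}
In the last two, $u$ has been rescaled. The profile $x_5$ is the next $x_0$.
The reduced map acts on the two parameters of $A$.

Let $E_1(u)=\int_u^\infty e^{-v}v^{-1}\,dv$, and define
\[
F(u)=puE_1(u),\qquad F_2(u)=pu\int_u^\infty\frac{f(F(v))}{v^2}\,dv,\qquad
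b_1=\int_{\tau/2}^\infty\frac{f(F(u))}{u^2}\,du .
\]
We use coordinates $\zeta=(\sigma,\kappa)$, with $\mu=e^\sigma$, on
\[
\mathcal D_0=\{(\tau L)^{-1}\leqs\mu\leqs2L,\ |\tau\kappa-1|\leqs\tfrac12\}.
\]
Set
\[
A(u)=\frac{\mu u}{2\tau}\Big(1-\kappa\log\frac u{2\tau}\Big),
\]
and let $u(z)$ be the inverse function of $A$. Define
\begin{align*}
b_2&=\int_{3\tau/2}^{\tau^{10}}\frac{f(A+F_2)}{u^2}\,du,\qquad
F_3(z)=pu(z)\int_z^{\tau^4}\frac{f(z')u'(z')}{u(z')^2}\,dz',\\
b_3&=qb_1E_1\big(qb_1u(2\tau)\big)
+\int_{\tau/2}^{2\tau}f\big(qb_1u(z)+F_3(z)\big)\frac{u'(z)}{u(z)^2}\,dz,
\end{align*}
and
\begin{equation}\label{e:half1}
\varrho=\tau b_2/b_1,\qquad\nu=\tau b_3/b_1 .
\end{equation}
This is the first half of the map. For the second half, put
\[
H(u)=p\tau\int_{\max(u,\tau/2)}^\infty\frac{f(\varrho v/\tau+F(v))}{v^2}\,dv,
\qquad h=H(\tau/2),\qquad m=\frac h\nu,
\]
and $V(s)=1+H(\tau e^{-s}/\nu)/\nu$. Let $\gamma=1+m$ be the final value of $V$,
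and let $\tau_1=\tau-\log2\tau$. Set
\begin{equation}\label{e:half2}
\alpha=\int\big(e^sf(e^{-s}V(s))-\gamma\mathbf 1_{s>0}\big)\,ds,\qquad
\kappa'=\frac1{\tau_1+\alpha/\gamma},\qquad
\mu'=e^{\sigma'}=\frac{2\tau q\gamma}{\kappa'} .
\end{equation}
The {\bfseries\itshape reduced map} is $G(\sigma,\kappa)=(\sigma',\kappa')$. We
consider it on $\mathcal D=\mathcal D_0\cap\{\varrho\geqs\tau-3L\}$.

If $V\equiv1$, then $\gamma=1$ and $\alpha=-c_E$, where $c_E$ is Euler's
constant. We denote the corresponding value of~\eqref{e:half2} by
$\zeta_\infty$. Thus $\kappa_\infty=(\tau_1-c_E)^{-1}$ and
$\mu_\infty=2\tau q/\kappa_\infty$.

\subsection{Estimates}

Set $\Omega(x)=E_1(x)-e^{-x}$ and
$\Omega_1(x)=\int_x^\infty\Omega(y)y^{-1}\,dy$. Since $\Omega'=-f'(x)/x$, the
function $\Omega$ has a single zero $\mu_c$. It lies in $(0,1)$, and
$\Omega'(\mu_c)<0$. Moreover $\Omega<0$ on $(\mu_c,\infty)$, so
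$\Omega_1(\mu_c)<0$.

\begin{lemma}\label{l:one}
On $\mathcal D_0$ we have
\[
\varrho=\frac{\tau^2}2\Big(\mu E_1(\mu)+\frac{e^{-\mu}}{2\tau}\Big)
\big(1+\tO(\tau^{-1})\big),\qquad\nu=\frac\mu2\big(1+\tO(\tau^{-1})\big).
\]
All derivatives of $\log\varrho$ and $\log\nu$ with respect to
$(\sigma,\kappa,P)$ are $\tO(1)$. Up to errors $\tO(\varrho/\tau)$,
\[
\varrho_\sigma=\tfrac{\tau^2}2\mu\Omega(\mu),\qquad
\varrho_{\sigma\sigma}=\tfrac{\tau^2}2\mu(\mu\Omega)'(\mu),\qquad
\varrho_\kappa=-\tfrac{\tau^2}2\mu\Omega_1(\mu),\qquad\varrho_P=0,
\]
and
\begin{equation}\label{e:J1}
J_1:=\frac{\partial(\varrho,\log\nu)}{\partial(\sigma,\kappa)}
=\frac{\tau^2\mu}2\Big[\Omega(\mu)\Big(1-\log\frac\tau\mu\Big)+\Omega_1(\mu)\Big].
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:one}]
Let $\sigma$, $\kappa$, and $P$ range over complex discs of radius $L^{-10}$,
with the $\kappa$-disc centered at $0$. The integrals defining $b_1,b_2,b_3$ are
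holomorphic there, and $f$ is evaluated only in a thin sector about the positive
axis. We have
\begin{align*}
F&=pe^{-u}\big(1+O(\tau^{-1})\big)&&(u\geqs\tau/2),\\
F_2&=p^2u^{-1}e^{-u}\big(1+O(\tau^{-1})\big)&&(u\geqs3\tau/2).
\end{align*}
So $f(F)$ is negligible outside $|u-\tau|\leqs L^2$, and $f(F_2)$ is negligible
outside $|u-2\tau|\leqs L^2$. Since $\int_\RR f(e^r)\,dr=1$, each has integral
$1+\tO(\tau^{-1})$. In particular $b_1=\tau^{-2}(1+\tO(\tau^{-1}))$.

Write $f(A+F_2)=f(A)e^{-F_2}+e^{-A}f(F_2)$. The factor $e^{-F_2}$ passes from
$0$ to $1$ within $|u-2\tau|\leqs L^2$, where $A=\mu+\tO(\mu/\tau)$. Hence
\[
2\tau b_2=\Big(\int_1^{\tau^9/2}f\big(\mu v(1-\kappa\log v)\big)\frac{dv}{v^2}
+\frac{e^{-\mu}}{2\tau}\Big)\big(1+\tO(\tau^{-1})\big).
\]
The integral is $\mu E_1(\mu)(1+o(1))$ on the polydisc. At $\kappa=0$, up to
negligible errors, it equals $\mu E_1(\mu)$ and its $\kappa$-derivative is
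\[
-\mu\int_\mu^\infty f'(x)\log(x/\mu)\frac{dx}x=-\mu\Omega_1(\mu).
\]

Next let $\vartheta(z)=zu'(z)/u(z)$. For $\tau/2\leqs z\leqs2\tau$ we have
$F_3=\vartheta pe^{-z}(1+O(\tau^{-1}))$ and $qb_1u=\tO(\tau^{-2})$. The first
term of $b_3$ is $\tO(\tau^{-5})$. Therefore
\[
b_3=\frac{\vartheta(\tau)}{\tau u(\tau)}\big(1+\tO(\tau^{-1})\big).
\]
At $\kappa=0$ the main term is $\mu/(2\tau^3)$, and its logarithmic
$\kappa$-derivative is $1-\log(\tau/\mu)$.

On $\mathcal D_0$ we have $\kappa=O(\tau^{-1})$. All assertions now follow from
Cauchy's estimates.
\end{proof}

We study the second half of $G$ in two zones. In the first, $m$ is of
polynomial size.

\begin{lemma}\label{l:two}
Suppose $(3\tau L)^{-1}\leqs\nu\leqs2L$ and
$\tau-3L\leqs\varrho\leqs\tau-L-\log\nu$. Then
\begin{equation}\label{e:marg}
\sigma'=\log(2\tau^2q)+\tau-\varrho-\log\nu+\tO(\tau^{-1}),\qquad
\kappa'=\tau^{-1}+\tO(\tau^{-2}).
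\end{equation}
The error bounds also hold for all derivatives in $(\varrho,\log\nu,P)$.
Furthermore,
\begin{equation}\label{e:J2}
J_2:=\frac{\partial(\sigma',\kappa')}{\partial(\varrho,\log\nu)}
=\frac{\kappa'^2}\gamma\Big[(1+o(1))\big(\gamma e^{-\gamma\nu}-e^{-\nu}\big)
+\tO\Big(\frac1{\nu\tau}\Big)\Big].
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:two}]
Let $\varrho$, $\log\nu$, and $P$ range over complex discs of radius $L^{-10}$.
For $u=\tau+\tO(1)$ we have $\varrho u/\tau=\varrho+u-\tau+\tO(\tau^{-1})$.
Using $F$ as the variable of integration, we get
\[
H(u)=e^{\tau-\varrho}\big(1-e^{-F(u)}\big)\big(1+\tO(\tau^{-1})\big)
\qquad(|u-\tau|\leqs L^2).
\]
To the right of this range $H$ is negligible, and to the left $h-H$ is
negligible. So $h=e^{\tau-\varrho}(1+\tO(\tau^{-1}))$. Since $|m|\geqs\tau/2$,
\[
\log\gamma=\tau-\varrho-\log\nu+\tO(\tau^{-1}).
\]

Replace $V$ in~\eqref{e:half2} by the step function that jumps from $1$ to
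$\gamma$ at $u=\tau$. Up to a negligible error, the integrand changes only on an
$s$-interval of length $\tO(\tau^{-1})$, and there it changes by $O(1/\nu)$. For
the step function the integral is explicit. We obtain
\[
\alpha=E_1(\nu)-\gamma\big(\log\gamma+c_E+E_1(\gamma\nu)\big)
+\tO\big((\nu\tau)^{-1}\big).
\]
In particular $\alpha/\gamma=\tO(1)$, which gives~\eqref{e:marg}. Finally,
\[
J_2=-\frac{\kappa'^2}{\gamma}\,
\frac{\partial(\log\gamma,\alpha)}{\partial(\varrho,\log\nu)} .
\]
At fixed $\gamma$, the derivative of the explicit part of $\alpha$ with respect
to $\log\nu$ is $\gamma e^{-\gamma\nu}-e^{-\nu}$. This gives~\eqref{e:J2}.
\end{proof}

The second zone is the {\bfseries\itshape fold zone} $\mu_c/2\leqs\mu\leqs1$.
There $\varrho\asymp\tau^2$. We write $O^*(y)$ for $y$ times a function whose
derivatives of all orders, including order zero, are tempered.

\begin{lemma}\label{l:three}
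In the fold zone, $e^{-\tau^2}\leqs m\leqs e^{-\tau^2/C}$, the derivatives of
$\log m$ are tempered, and
\[
\alpha=-c_E+m\bar\psi+O^*(m^2).
\]
The functions $\bar\psi$ and $\partial_\varrho\log h$ of $(\varrho,\log\nu)$ are
$\tO(1)$, as are their first and second derivatives. Moreover
\[
\partial_\varrho\log h=-1+o(1),\qquad\partial_\varrho\bar\psi=o(1),\qquad
\partial_{\log\nu}\bar\psi=f'(\nu)+o(1).
\]
Consequently $G=\zeta_\infty+O^*(m)$ and $|J_2|\asymp m^2\tau^{-2}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:three}]
Let $x_4=\varrho u/\tau+F(u)$, and let $\omega$ be the probability measure on
$u\geqs\tau/2$ proportional to $f(x_4)u^{-2}\,du$. For $u\leqs P-3L$ we have
$x_4\geqs\tau^3/2$. For $u\geqs P+1$ we have
$x_4(u)-x_4(P)\geqs\tau(u-P)/C$. Hence $\omega$ is concentrated on
$u=\tau+O(L)$, with exponentially small tails, and
$\log h=-\varrho(1+o(1))$. This bounds $m$. Differentiation under the integral
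shows that the derivatives of $\log m$ are tempered.

Linearize~\eqref{e:half2} at $V\equiv1$. A unit step in $V$ at time $t$ changes
$\alpha$ at the rate
\[
\psi(t)=\int\big(\mathbf 1_{s>t}f'(e^{-s})-\mathbf 1_{s>0}\big)\,ds,
\qquad\psi'(t)=-f'(e^{-t}).
\]
So $\bar\psi=\int\psi(-\log(\nu u/\tau))\,d\omega(u)$. A $\varrho$-derivative of
$f(x_4)$ multiplies it by $(x_4^{-1}-1)u/\tau$, which equals
$-1+\tO(\tau^{-1})$ where $\omega$ is concentrated. The stated derivative
estimates follow. They give
\[
\frac{\partial(\gamma,\alpha)}{\partial(\varrho,\log\nu)}
=-m^2\big(f'(\nu)+o(1)\big).
\]
Here $\nu\leqs\frac12+o(1)$, so $f'(\nu)$ is bounded away from $0$. The Jacobian
of $(\gamma,\alpha)\mapsto(\sigma',\kappa')$ has modulus $\asymp\tau^{-2}$.
\end{proof}

\subsection{The critical orbit}

In the fold zone, $G$ is almost constant and has its critical point near
$\mu=\mu_c$. The critical value is $\zeta_\infty$ up to $O^*(m)$. We now choose
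$P$ so that $\zeta_\infty$ is sent to the stable manifold of a saddle.

Let $I_\sigma=[\log(\mu_c/2),\log2L]$. Let $\Pi$ be the set of points of
$\mathcal D$ with $L-2\leqs\mu\leqs L$ and $\sigma'\in I_\sigma$.

\begin{proposition}\label{p:model}
The map $G$ has a saddle $O\in\Pi$ with multipliers
\[
\lambda_u\asymp\tau L,\qquad|\lambda_s|\asymp\tau^{-7/2}L^{-1}.
\]
Its unstable manifold contains a graph $\kappa=\kappa_u(\sigma)$ over
$I_\sigma$. Its local stable manifold is a graph $\sigma=\sigma_s(\kappa,P)$ in
$\Pi$. Put $\ell_0=\sigma-\sigma_s(\kappa,P)$ and $\ell=\ell_0\circ G$. There is
a parameter $P_*$, with $c=\frac34+o(1)$, at which the following hold.
\begin{enumerate}[\bfseries(M1)]
\item $\ell(\zeta_\infty)=0$ and $|\frac d{dP}\ell(\zeta_\infty)|\asymp\tau$.
\item The function $m^{-1}\frac d{d\sigma}\ell(G(\sigma,\kappa_u(\sigma)))$ has a
zero $\sigma_0=\log\mu_c+\tO(\tau^{-1})$. Its derivative at $\sigma_0$ has
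modulus $\asymp\tau^3$.
\item $|\det DG|\geqs\tau^{-C}$ on $\Pi$ and at $\zeta_\infty$. At
$\zeta_0=(\sigma_0,\kappa_u(\sigma_0))$ we have $|\det DG|\geqs\tau^{-C}m^2$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:model}]
For $L-2\leqs\mu\leqs L$ we have $\varrho=\frac12\tau^2e^{-\mu}(1+o(1))$. This
decreases through $\tau$ as $\mu$ increases. By~\eqref{e:marg}, $\Pi$ is a thin
strip that crosses the whole range of $\kappa$. It lies in the zone of
Lemma~\ref{l:two}, and $e^{-\mu}=(2+o(1))/\tau$ on it. Lemmas~\ref{l:one}
and~\ref{l:two} give
\[
DG=\begin{pmatrix}(1+o(1))\tau L&O(\tau)\\ \tO(\tau^{-1})&\tO(\tau^{-1})\end{pmatrix},
\qquad\partial_P\sigma'=\tO(1),\qquad\partial_P\kappa'=\tO(\tau^{-2}).
\]
The image of $\Pi$ crosses $\Pi$, and the cones $|d\kappa|\leqs|d\sigma|$ and
$|d\sigma|\leqs|d\kappa|$ are invariant under $DG$ and $DG^{-1}$, respectively.
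So $\Pi$ contains a saddle $O$ with $\lambda_u\asymp\tau L$, and its invariant
manifolds are graphs as stated. We have $|\partial_\kappa\sigma_s|\leqs1$.
Differentiating the invariance relation for $\sigma_s$ gives
$\partial_P\sigma_s=\tO(\tau^{-1})$.

Consider a graph over $\sigma$ whose first two derivatives are bounded by $1$.
Along its intersection with $\Pi$ we have $d\sigma'/d\sigma\asymp\tau L$ and
$d^2\sigma'/d\sigma^2=\tO(\tau)$. So the first two derivatives of $\varrho$ and
$\log\nu$ with respect to $\sigma'$ are $\tO(1)$. By~\eqref{e:marg}, the image
is a graph whose first two derivatives are $\tO(\tau^{-2})$. The same bounds
therefore hold for $\kappa_u$.

On $\Pi$, formula~\eqref{e:J1} gives $J_1\asymp\tau L^2$. We also have
$e^{-\nu}\asymp\tau^{-1/2}$ and $\gamma\asymp\mu'\tau L$, and
$\gamma e^{-\gamma\nu}$ is negligible. Thus~\eqref{e:J2} gives
\[
|\det DG|\asymp\tau^{-5/2}L/\mu'\qquad\text{on }\Pi .
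\]
At $O$ we have $\mu'\asymp L$, and the estimate of $\lambda_s$ follows.

Next, $\mu_\infty=(2c+o(1))/(\tau L)$, and so
$\varrho(\zeta_\infty)=(c+\frac14+o(1))\tau$. As $c$ passes through
$\frac34+o(1)$, the point $\zeta_\infty$ crosses the zone of Lemma~\ref{l:two}
and $\sigma'$ sweeps over $I_\sigma$. Hence $\ell(\zeta_\infty)$ vanishes at
some $P_*$. At this parameter and at the point $\zeta_\infty$,
\[
\ell_\sigma=-(\tfrac34+o(1))\tau,\qquad\ell_\kappa=\tO(\tau),\qquad\ell_P=\tO(1).
\]
Since $d\zeta_\infty/dP=(1,0)$, we obtain \textbf{(M1)}.

At $\zeta_\infty$ the bracket in~\eqref{e:J1} is $-(\frac32+o(1))L^2$. Also
$\gamma\nu=\mu'/2+o(1)=L/2+O(1)$ and $\gamma\asymp\tau L^2$. Hence the term
$\gamma e^{-\gamma\nu}\asymp\tau^{1/2}L^2$ dominates the bracket
in~\eqref{e:J2}. This proves \textbf{(M3)} at $\zeta_\infty$.

In the fold zone, Lemma~\ref{l:three} and~\eqref{e:half2} give
\[
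\ell\circ G=\ell_\sigma(\zeta_\infty)\,e^{W},\qquad
W=\log h-\log\nu+\log\big(1+c_*(\bar\psi+c_E)+O^*(m)\big),
\]
where $c_*=\tO(\tau^{-1})$ is a constant. As a function of $(\varrho,\log\nu)$,
$W$ has $W_\varrho=-1+o(1)$, and its first and second derivatives are $\tO(1)$.
Along the graph of $\kappa_u$,
\[
\frac{d\varrho}{d\sigma}=\frac{\tau^2}2\mu\Omega(\mu)+\tO(\tau),\qquad
\frac{dW}{d\sigma}=W_\varrho\frac{d\varrho}{d\sigma}+\tO(1).
\]
So $dW/d\sigma$ vanishes at a point where $\mu=\mu_c+\tO(\tau^{-1})$ and
$d\varrho/d\sigma=\tO(1)$. At this point
\[
\frac{d^2W}{d\sigma^2}=W_\varrho\frac{d^2\varrho}{d\sigma^2}+\tO(1)
=-\Big(\frac12\mu_c^2\,\Omega'(\mu_c)+o(1)\Big)\tau^2 .
\]
This proves \textbf{(M2)}. At the same point
$J_1=(\frac12\mu_c\Omega_1(\mu_c)+o(1))\tau^2$, and Lemma~\ref{l:three}
completes the proof of \textbf{(M3)}.
\end{proof}

\section{Theory of rank one attractors}\label{s:r1t}

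Let $a_*\approx-1.54$ be the parameter at which the third iterate of the
critical point of $X\mapsto X^2+a$ is the orientation-reversing fixed point. Let
$Q=[-1.7,1.7]\times[-0.05,0.05]$. Consider a sequence of families
$T_{a,N}:Q\to Q$, defined for $a$ in a small fixed interval about $a_*$, with
the following properties.
\begin{enumerate}[\bfseries(G1)]
\item The maps are $C^3$ in $(X,Y,a)$ and each $T_{a,N}$ is an embedding. The
ratios $|\det DT_{a,N}(z)/\det DT_{a,N}(z')|$ are bounded uniformly in $z$, $z'$,
$a$, and $N$.
\item As $N\to\infty$, the maps converge in $C^3$, jointly in $(X,Y,a)$, to the
singular limit $(X^2+Y+a,0)$.
\end{enumerate}

\begin{theorem}[Wang and Young~\cite{WY01, WY03}]\label{t:wy}
Assume \textup{\textbf{(G1)}} and \textup{\textbf{(G2)}}. For every large $N$
there is a positive-measure set of $a$ for which $T=T_{a,N}$ has the following
properties.
\begin{enumerate}[\bfseries(S{A}1)]
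\item For Lebesgue almost every $z\in Q$,
$\limsup n^{-1}\log\|DT^n(z)\|>0$.
\item There are finitely many ergodic SRB measures, and at least one. These are
invariant measures with a positive Lyapunov exponent and absolutely continuous
conditional measures on unstable curves. Lebesgue almost every $z\in Q$ is
generic for one of them.
\item H\"older observables satisfy the central limit theorem for each ergodic
SRB measure. Their correlations decay exponentially for each mixing SRB measure
of a power of $T$.
\end{enumerate}
\end{theorem}

This is the rank one theorem, as formulated in~\cite[Section~4]{Ott}, for a
particular singular limit. The case of interval maps is covered by the appendix
of~\cite{WY01}. The other hypotheses of that theorem hold for our limit. The map
$X^2+a_*$ has negative Schwarzian derivative, and its critical orbit lands on a
repelling fixed point, so it is a Misiurewicz map. Along the orbit of the
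critical value, the derivative has modulus greater than $3$ at the first step
and greater than $1.6$ afterwards. Hence the transversality sum has modulus at
least $1-\frac13(1-1.6^{-1})^{-1}>0$. Nondegeneracy at the turn holds because
$\partial_Y(X^2+Y+a)=1$.

We also use the finitely smooth linearization theorem with parameters.

\begin{theorem}[\cite{Ste, Tak, Sel}]\label{t:lin}
There exists $r\geqs10$ with the following property. Consider a $C^r$
one-parameter family of planar diffeomorphisms with a saddle. Suppose that its
multipliers $0<\lambda_2<1<\lambda_1$ satisfy
$\lambda_1^{-4}\leqs\lambda_2\leqs\lambda_1^{-3}$, and that
$\lambda_1^i\lambda_2^j\ne1$ for all $i,j\geqs0$ with $1\leqs i+j\leqs r$. Then
the family is linear in local coordinates that are $C^{10}$ jointly in the point
and the parameter.
\end{theorem}

The next lemma passes from a Banach space to the plane. It is a quantitative
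form of the standard graph transform. In our applications, the third coordinate
of $\RR^3$ is a parameter that the map preserves.

\begin{lemma}[Reduction]\label{l:red}
For every $k\geqs1$ there exists $\beta$ such that the following holds. Let
$\mathbb B$ be the unit ball of a Banach space $\mathbb X$, and let
$\mathcal F=(\Phi,\Psi):\RR^3\times\mathbb B\to\RR^3\times\mathbb X$ be
$C^{k+3}$. Suppose that $\Phi(\cdot,0)$ is a diffeomorphism of $\RR^3$. Suppose
that the derivatives of $\Phi$ and $\Phi(\cdot,0)^{-1}$ of orders
$1,\dots,k+3$ are bounded by $M\geqs2$, and that
$\|\Psi\|_{C^{k+3}}\leqs\varepsilon\leqs M^{-3\beta}$. Then there are $C^k$ maps
$g:\RR^3\to\mathbb X$ and $\pi:\RR^3\times M^{-\beta}\mathbb B\to\RR^3$ with
these properties.
\begin{enumerate}[(a)]
\item $\|g\|_{C^k}\leqs\varepsilon M^\beta$, the graph of $g$ is invariant, and
$T(\zeta)=\Phi(\zeta,g(\zeta))$ is a diffeomorphism.
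\item $\pi\circ\mathcal F=T\circ\pi$ and $\pi(\zeta,g(\zeta))=\zeta$. The
derivatives of $\pi$ of orders $1,\dots,k$ are bounded by $M^\beta$, and
$\|\partial_\zeta\pi-I\|\leqs\frac12$.
\item The function $d(\zeta,w)=w-g(\zeta)$ satisfies
$\|d\circ\mathcal F^N\|_{C^k}\leqs(\varepsilon M^\beta)^N$ for all $N\geqs1$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:red}]
Write $y\preceq y'$ if $y\leqs M^Cy'$ with $C=C(k)$. If $\|g\|_{C^{k+2}}$ is
less than a suitable negative power of $M$, then $\Phi_g=\Phi(\cdot,g(\cdot))$
is a diffeomorphism, and its inverse has derivatives $\preceq1$. Put
$g_*=\Psi(\cdot,g(\cdot))\circ\Phi_g^{-1}$. By the chain rule,
\[
\|g_*\|_{C^{k+2}}\preceq\varepsilon,\qquad
\|g_*-\tilde g_*\|_{C^{k+1}}\preceq\varepsilon\|g-\tilde g\|_{C^{k+1}} .
\]
For large $\beta$, the iterates of $0$ converge in $C^{k+1}$ to a fixed point
$g$. This proves (a).

The function $d\circ\mathcal F=\Psi-g\circ\Phi$ vanishes on the graph. Hence
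$d\circ\mathcal F=\Lambda d$, where $\Lambda$ is operator-valued and
$\|\Lambda\|_{C^k}\preceq\varepsilon$. The derivatives of $\mathcal F^N$ and
$T^{-N}$ through order $k+1$ are at most $M^{CN}$. Applying the product rule to
$d\circ\mathcal F^N=(\Lambda\circ\mathcal F^{N-1})\cdots\Lambda\,d$ gives (c).

Let $\pi_N$ be $T^{-N}$ composed with the first component of $\mathcal F^N$.
Since $\Phi=T+\Lambda'd$ with $\|\Lambda'\|_{C^k}\preceq1$, we have
\[
\|\pi_{N+1}-\pi_N\|_{C^k}\leqs M^{C(N+1)}\|d\circ\mathcal F^N\|_{C^k}.
\]
So $\pi_N$ converges in $C^k$, and the limit $\pi$ satisfies the two identities
in (b). The terms with $N\geqs1$ have sum $\preceq\varepsilon$. The
$\zeta$-derivative of $\pi_1-\pi_0$ is $\preceq\|d\|+\|Dg\|$. This gives the
remaining bounds.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

\subsection{The return map}

For $\zeta\in\mathcal D_0$, let $\varphi_\zeta(s)=A(e^{-s})+F_2(e^{-s})$. This is
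a positive element of $\mathcal C$, and it is affine in $(\mu,\mu\kappa)$. Given
$\varphi$, determine $\zeta$ by requiring $\varphi=\varphi_\zeta$ at $s=-\tau/2$
and $s=-\tau/4$. Let $\Sigma$ be the affine hyperplane on which equality also
holds at $s=\tau/2$. We write points of $\Sigma$ as
\[
\varphi=\varphi_\zeta e^w,\qquad
w\in\mathbb X=\{w\in\mathcal C:w(-\tau/2)=w(-\tau/4)=w(\tau/2)=0\},
\]
and we use $(\zeta,w)$ as coordinates.

Call a value of $x$ {\bfseries\itshape high} if it is at least $\tau^4$. Over a
bounded number of delay intervals, $|\log x|\leqs C\tau$, because
$\dot x\geqs-x$ and $f\leqs1$. The feedback from high values is therefore
$O(e^{-\tau^3})$, both absolutely and relative to $x$.

\begin{lemma}\label{l:temp}
Fix $n$ and $k$. Let $x$ be the solution with initial segment
$\varphi_\zeta e^w$, where $\zeta\in\mathcal D_0$ and $\|w\|\leqs\tau^{-4}$. For
$t\leqs n\tau$, the derivatives of $\log x(t)$ in $(\zeta,w,P)$ through order
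$k$ are tempered. For $k\tau\leqs t\leqs n\tau$, the same holds for mixed
derivatives that involve $t$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:temp}]
Let $y=\log x$. The $k$th derivative of $f(e^y)$ is bounded by
$C(1+x)^kf(x)$. Unless $x$ is high, this is a tempered multiple of $f(x)$. In
the formula
\[
x(t)=e^{-(t-t_0)}x(t_0)+p\int_{t_0}^te^{-(t-s)}f(x(s-\tau))\,ds,
\]
all terms are positive. So the time-$\tau$ map, written in terms of $y$, has
tempered derivatives on $\{|y|\leqs C\tau\}$. This proves the first assertion.

For the second, write $\dot y=-1+\rho$ with $\rho=pf(x(t-\tau))/x(t)$. Suppose
that $x(t-\tau)$ is not high and that $\dot y$ is tempered on the preceding
delay interval. Then $f(x(s-\tau))\asymp f(x(t-\tau))$ for
$t-\tau^{-C}\leqs s\leqs t$, and the formula above shows that $\rho$ is tempered.
The same comparison holds on the first interval, because $\log\varphi_\zeta$ has
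a tempered derivative and $\|w\|\leqs\tau^{-4}$. Each further derivative of
$\rho$ multiplies it by powers of $1+x(t-\tau)$ and by derivatives that have
already been bounded. Each delay interval adds one derivative in $t$.
\end{proof}

\subsection{Inclusion of the neglected terms}

We now show that $G$ describes the true return map.

\begin{proposition}\label{p:c0}
There exists $C_0$ such that for $\zeta\in\mathcal D$ and
$\|w\|\leqs\tau^{-C_0}$, the solution meets $\Sigma$ transversally at a time
$5\tau+O(L)$, at a point
\[
R(\zeta,w)=\big(G(\zeta)+O(\tau^C\|w\|)+\negl,\ \negl\big).
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:c0}]
Put $x_j(s)=x((j-2)\tau+s)$ and $v_j=e^sx_j$ for $|s|\leqs\tau/2$. The initial
segment is $x_2$, and
\begin{equation}\label{e:rec}
v_{j+1}(s)=e^{-\tau}v_j(\tau/2)+p\int_{-\tau/2}^se^{s'}f(x_j(s'))\,ds'.
\end{equation}
As before, $u=e^{-s}$. We write $\approx$ for equality up to a factor
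$1+\negl$. Since $v_j$ is increasing for $j\geqs3$, the following observation
applies. If $x_j(s_1)\geqs e^{0.4\tau}$ and $v_j(s_2)\geqs p\tau^{-C}$ for some
$s_1,s_2=O(L)$, then $x_j$ is high from $s_1$ to the end of the interval. The
same holds for $F$ and $F_2$. This justifies each use of the word ``high''
after a front below.

\emph{Step 1: the first two intervals.} Assume $w=0$. The profile $x_2$ is high
for $u\leqs3\tau/2$ and for $u\geqs\tau^{10}$, and $v_2(\tau/2)\approx pb_1$.
Where $A(u)\geqs\tau/2$ we have $u\geqs\tau^2/(3L)$, so $F_2$ is negligible
there. By~\eqref{e:rec},
\[
x_3\approx qb_1u+F_3\qquad\text{while }A(u)\geqs\tau/2,
\]
with $F_3$ read as $0$ for $A\geqs\tau^4$. Afterwards $x_3$ is high. It follows
that $v_3(\tau/2)\approx pb_2$ and $\int e^sf(x_3)\,ds\approx b_3$.

Put $\tilde u=qb_1u$. For $\tilde u\geqs\tau/2$ we have $A\geqs\tau^4/20$, and so
$x_3\approx\tilde u$. By~\eqref{e:rec} and~\eqref{e:half1},
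\[
x_4\approx\varrho\tilde u/\tau+F(\tilde u)\qquad(\tilde u\geqs\tau/2).
\]
Afterwards $x_4$ is high, and $v_4(\tau/2)\approx pb_3$.

\emph{Step 2: the third interval.} Let $\theta=\log v_5(-\tau/2)$. Then
$e^\theta\approx qb_3$ and $\theta=O(L)$. Define
\[
\widehat V(s)=e^sx(3\tau+\theta+s),\qquad|s|\leqs\tau/2 .
\]
This window extends beyond the third interval by $O(L)$, and the feedback in the
extra piece comes from high values. In the new time variable,
$e^{-s}\approx\nu\tilde u/\tau$. Since $m\geqs e^{-\tau^2}$,
equation~\eqref{e:rec} gives
\begin{equation}\label{e:V}
\widehat V=V+m\cdot\negl .
\end{equation}

Call a continuous function $U$, with $\gamma=U(\tau/2)$,
{\bfseries\itshape admissible} if $\frac12\leqs U\leqs2\gamma\leqs\tau^6$ and
\[
U=1+\negl\quad\text{for }e^{-s}\geqs\tau/2,\qquad
U=\gamma+\negl\quad\text{for }s\geqs3L .
\]
The function $\widehat V$ is admissible. Indeed, $h\leqs2\tau^3$ on
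$\mathcal D$. When $e^{-s}\geqs\tau/2$, the corresponding value of $x_4$ is at
least $\tau^{3/2}$, and when $s\geqs3L$ it is high.

\emph{Step 3: the last two intervals.} Start from $x_0=e^{-s}U$ with $U$
admissible. Define $\alpha$ and $\zeta(U)$ by~\eqref{e:half2}, integrating over
$|s|\leqs\tau/2$. Note that $\alpha=O(\gamma L)$. By~\eqref{e:rec},
\[
x_1\approx\gamma e^{-\tau}u+F(u)\qquad(u\geqs\tau/2).
\]
Afterwards $x_1$ is high, and $v_1(\tau/2)\approx p(\alpha+\gamma\tau/2)$. For
$u\geqs3\tau/2$ the profile $x_1$ is exponentially small, so
$f(x_1)\approx x_1$. Hence
\[
x_2\approx q\big(\alpha+\gamma(\tau+s)\big)e^{-s}+F_2(e^{-s}).
\]
This also holds for $u\leqs3\tau/2$, because there the terms involving $\gamma$
are negligible relative to $F_2$. By~\eqref{e:half2}, the right side is
$\varphi_{\zeta(U)}$. Thus
\begin{equation}\label{e:U}
\log S_{2\tau}(e^{-s}U)=\log\varphi_{\zeta(U)}+\negl .
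\end{equation}

\emph{Step 4: conclusion.} Near the end of the cycle, the defining function
$\log\varphi(\tau/2)-\log\varphi_{\zeta(\varphi)}(\tau/2)$ of $\Sigma$ has
derivative $-1+\negl$ along the solution. By~\eqref{e:U}, the solution meets
$\Sigma$ at a time $5\tau+\theta+\delta$ with $\delta$ negligible. Together
with~\eqref{e:V}, this proves the proposition for $w=0$.

For small $w$, Lemma~\ref{l:temp} shows that $\log x$ changes by
$O(\tau^C\|w\|)$. The lower bounds on $x_4$ in Step 2 persist, so $\widehat V$
is still admissible. Step 3 then applies.
\end{proof}

The map $R$ has limited smoothness, because the return time varies. Its iterates
are smoother.

\begin{proposition}\label{p:ck}
For every $k\geqs3$ there exists $j_k$ such that the following hold for each
fixed $j\geqs j_k$. The statements apply on neighborhoods of radius $\tau^{-C}$
of orbit segments of $G$ that stay at distance at least $\tau^{-C}$ from the
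boundary of $\mathcal D$.
\begin{enumerate}[(a)]
\item $R^j$ has tempered derivatives in $(\zeta,w,P)$ through order $k$. Its
$w$-component is negligible in $C^k$, and $R^j(\cdot,0)=(G^j,0)+\negl$ in $C^k$.
\item Let $g$ be negligible in $C^k$, and suppose that $G^j(\zeta)$ lies in the
fold zone. With $m$ evaluated at $G^j(\zeta)$,
\[
m^{-1}D_\zeta\big[R^{j+1}(\zeta,g(\zeta))\big]
=m^{-1}\big(DG^{j+1}(\zeta),0\big)+\negl\qquad\text{in }C^1 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:ck}]
The $j$th return time is defined by a single transversal crossing of $\Sigma$.
For large $j$, Lemma~\ref{l:temp} and the implicit function theorem show that
$R^j$ has tempered derivatives through order $k+1$. Proposition~\ref{p:c0} and
interpolation give (a).

For (b), consider the function $\widehat V$ in the last cycle. Its
$s$-derivative is a multiple of $pf(x_4)$, and each further derivative
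multiplies this by powers of $1+x_4$ and by tempered factors. As in
Lemma~\ref{l:temp}, the $s$-derivative is bounded pointwise by a tempered
multiple of its integral, up to $O(e^{-\tau^3})$. So $(\widehat V-1)/m$ has
tempered derivatives. By~\eqref{e:V} and interpolation,
\[
\dot V:=m^{-1}\partial_\zeta\widehat V=m^{-1}\partial_\zeta V+\negl .
\]
Hence $\widehat V+t\dot V$ is admissible for $|t|\leqs\tau^{-C}$. Both sides
of~\eqref{e:U} have tempered derivatives in $t$ along this line, because the
left side is a fixed-time map. By interpolation, \eqref{e:U} may be
differentiated in the direction $\dot V$.

It follows that the $\zeta$-derivative of the defining function of $\Sigma$ is
$m\cdot\negl$. The same is then true of $\partial_\zeta\delta$. This proves (b)
in $C^0$. The variational equation is linear and its data are $m\dot V$, so the
left side of (b) has tempered derivatives by Lemma~\ref{l:temp}. A final
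interpolation gives (b) in $C^1$.
\end{proof}

\subsection{The homoclinic tangency}

Take $r$ from Theorem~\ref{t:lin}. Fix an even integer $j\geqs j_{r+4}$, and
consider $R^j$ with $P$ appended as a third coordinate. Multiply $w$ by a large
power of $\tau$, so that its domain contains the unit ball.

We modify the map outside a ball of radius $\tau^{-C}$ about $(O,P_*)$. Using a
cutoff function, we interpolate its $(\zeta,P)$-component with the affine
approximation of $(G^j,P)$ and its $w$-component with $0$. By \textbf{(M3)} and
Proposition~\ref{p:ck}(a), the modified map $\mathcal F$ satisfies the
hypotheses of Lemma~\ref{l:red} with $k=r+1$, with $M$ tempered and
$\varepsilon$ negligible. We obtain $g$, $\pi$, and a planar family
$\widetilde G$ such that, on a smaller ball $\mathcal N$ of radius $\tau^{-C}$,
\[
g=\negl,\qquad\pi(\cdot,0)=\mathrm{id}+\negl,\qquad
\widetilde G=G^j+\negl\qquad\text{in }C^r .
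\]
The family $\widetilde G$ has a saddle near $O$, with multipliers
$\lambda_1=\lambda_u^j(1+\negl)$ and $\lambda_2=\lambda_s^j(1+\negl)$. The
hyperbolicity constants are tempered. By the graph transform and interpolation,
the local invariant manifolds of $\widetilde G$ are therefore negligibly
$C^3$-close to those of $G$.

The map $G$ contracts its stable manifold, and $G^{-1}$ contracts its unstable
manifold, by a power of $\tau$ at each step. So there is an $i\geqs j$,
independent of $\tau$, such that at $P_*$ both $G^{-i}(\zeta_0)$ and
$G^{i+1}(\zeta_\infty)$ lie well inside $\mathcal N$. Here the preimage is taken
along the unstable manifold in $\Pi$. Near $G^{-i}(\zeta_0)$, define the
transition
\[
K(\zeta)=\pi\circ R^{2i+2}(\zeta,g(\zeta)).
\]

\begin{proposition}\label{p:tan}
There is a parameter $P^\sharp=P_*+\negl$ at which $K$ maps the local unstable
manifold of $\widetilde G$ to a curve that has a quadratic tangency with the
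local stable manifold of $\widetilde G$. The tangency unfolds with nonzero speed
in $P$, and $K$ is a local diffeomorphism at the point that maps to it.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:tan}]
Write $K$ as the composition of $R^{i+1}(\cdot,g(\cdot))$ and
$\pi\circ R^{i+1}$. Apply Proposition~\ref{p:ck}(b) to the first factor and
Proposition~\ref{p:ck}(a) to the second. This gives
\begin{equation}\label{e:K}
K=G^{2i+2}+\negl,\qquad m^{-1}D_\zeta K=m^{-1}DG^{2i+2}+\negl .
\end{equation}
The first estimate holds in $C^1$ with respect to $(\zeta,P)$, and the second in
$C^1$ with respect to $\zeta$. By Lemma~\ref{l:three}, $m^{-1}DG^{2i+2}$ is
tempered. By \textbf{(M3)}, its determinant has a tempered reciprocal. So $K$ is
a local diffeomorphism.

Parametrize the unstable curve of $\widetilde G$ by the $\sigma$-coordinate of
its image under $G^i$. Let $\mathfrak t(\sigma,P)$ be the horizontal distance,
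with sign, from its $K$-image to the local stable manifold of $\widetilde G$.
The corresponding function for $G$ is
\[
\mathfrak t_0=(\ell_0\circ G^{i+1})\big(G(\sigma,\kappa_u(\sigma))\big).
\]
Near $\zeta_\infty$ we have $\ell_0\circ G^{i+1}=\chi\ell$, where $\chi\geqs1$
has tempered derivatives. Restrict $P$ to a negligible distance from $P_*$. Then
$\ell(G(\sigma,\kappa_u))$ is negligible, and~\eqref{e:K} gives
\[
m^{-1}\partial_\sigma\mathfrak t
=\chi\,m^{-1}\frac d{d\sigma}\ell\big(G(\sigma,\kappa_u(\sigma))\big)+\negl
\qquad\text{in }C^1\text{ with respect to }\sigma .
\]
By \textbf{(M2)}, $\mathfrak t(\cdot,P)$ has a nondegenerate critical point
$\sigma(P)=\sigma_0+\negl$. The critical value is
$\chi\ell(\zeta_\infty)+\negl$. By \textbf{(M1)}, it vanishes at some
$P^\sharp=P_*+\negl$, and $\partial_P\mathfrak t\ne0$ there.
\end{proof}

\subsection{Verification of (G1) and (G2)}

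By Proposition~\ref{p:model},
\[
\lambda_u^{i_1}|\lambda_s|^{i_2}\asymp\tau^{i_1-7i_2/2}L^{i_1-i_2}.
\]
This tends to $0$ or $\infty$ unless $i_1=i_2=0$. So Theorem~\ref{t:lin} applies
to $\widetilde G$ when $\tau$ is large. We also have $\lambda_1^2\lambda_2<1$.
From now on $\tau$ is large and fixed, and constants may depend on it.

Choose coordinates $(\xi,\eta)$ in which
$\widetilde G(\xi,\eta)=(\lambda_1\xi,\lambda_2\eta)$. Near the saddle of
$\mathcal F$, use $(\xi,\eta)\circ\pi$ and $d=w-g(\zeta)$ as coordinates on
$\Sigma$. This is possible by Lemma~\ref{l:red}(b). After composing the
transition on both sides with a fixed power of $R^j$, we may assume that it
starts and ends in this chart. Denote it by $\mathcal T$, and let
$K_1,K_2$ be its first two components, as functions of $(\xi,\eta,d,P)$.

By Proposition~\ref{p:tan}, the function $K_1(\cdot,0,0,P)$ has a nondegenerate
critical point $\xi_c(P)$, and the critical value has a simple zero at
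$P^\sharp$. At $(\xi_c,0,0,P)$, put
\[
c_2=\tfrac12\partial_\xi^2K_1,\qquad c_1=\partial_\eta K_1,\qquad
c_0=\partial_\xi K_2 .
\]
We have $c_2\ne0$. Since $K$ is a local diffeomorphism and $\partial_\xi K_1=0$,
we also have $c_0c_1\ne0$.

Consider the return map $\mathcal R_N=R^{jN}\circ\mathcal T$. Near the point
$(\xi_c,0,0)$, on the set where $\lambda_1^NK_1$ is close to $\xi_c$, the
intermediate iterates stay in the chart. There
\[
\mathcal R_N=\big(\lambda_1^NK_1,\ \lambda_2^NK_2,\
d\circ\mathcal F^N\circ\mathcal T\big).
\]
Let $\eta_c(P)$ solve $\eta_c=\lambda_2^NK_2(\xi_c,\eta_c,0,P)$, and rescale:
\begin{gather*}
X=c_2\lambda_1^N(\xi-\xi_c),\qquad Y=c_1c_2\lambda_1^{2N}(\eta-\eta_c),\qquad
Z=\lambda_1^{3N}d,\\
a=c_2\lambda_1^{2N}\big(K_1(\xi_c,\eta_c,0,P)-\lambda_1^{-N}\xi_c\big).
\end{gather*}
The last bracket converges in $C^8$ to the critical value. It therefore has a
simple zero $P_N\to P^\sharp$. On bounded sets, $a$ is asymptotically a nonzero
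multiple of $\lambda_1(P_N)^{2N}(P-P_N)$, and we use it as the parameter. In the
new variables, Taylor's formula gives
\begin{equation}\label{e:henon}
X'=X^2+Y+a+r_1,\qquad Y'=e_N(X+r_2),\qquad Z'=\Psi_N,
\end{equation}
where $e_N$ is the value of $c_0c_1(\lambda_1\lambda_2)^N$ at $P_N$. On bounded
sets of $(X,Y,a,Z)$, the $C^6$ norms of $r_1$ and $r_2$ are
$O(\lambda_1^{-N}+(\lambda_1\lambda_2)^N)$, up to powers of $N$. So they tend to
$0$. By Lemma~\ref{l:red}(c),
\[
\|\Psi_N\|_{C^6}\leqs C(\lambda_1^3\varepsilon M^\beta)^N .
\]

Cut off $X^2$ as a function of $X$, and cut off $r_1$, $r_2$, and $\Psi_N$ as
functions of $(X,Y,a)$, outside a fixed large box. For $Z=0$, the first two
components of~\eqref{e:henon}, together with $a$, then define a diffeomorphism
of $\RR^3$. The derivatives of its inverse through order $6$ are
$O(|e_N|^{-6})$. Recall that $\varepsilon M^\beta$ is negligible in $\tau$,
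whereas $\lambda_1$ and $\lambda_2^{-1}$ are tempered. So if $\tau$ was chosen
large enough, Lemma~\ref{l:red} applies to~\eqref{e:henon} with $k=3$ for all
large $N$. It provides an invariant graph $g_N$, with $\|g_N\|_{C^3}\to0$, and a
projection $\pi^{(N)}$. On the graph, $\mathcal R_N$ is the map
\[
T_{a,N}(X,Y)=\big(X^2+Y+a+o(1),\ e_N(X+o(1))\big),
\]
with errors in $C^3$ jointly in $(X,Y,a)$. For $a$ near $a_*$, this map embeds
$Q$ into its interior, and $\det DT_{a,N}=-e_N(1+o(1))$. Since $e_N\to0$, both
\textbf{(G1)} and \textbf{(G2)} hold.

Fix a large $N$. Theorem~\ref{t:wy} gives a positive-measure set of $a$, and we
let $\Delta(\tau)$ be the corresponding set of $p$. It has the stated asymptotic
form by Proposition~\ref{p:model}. Let $\mathcal R=\mathcal R_N$, and let
$\mathcal S$ be the graph of $g_N$ over the interior of $Q$. Let $\mathcal U$ be
the preimage of the interior of $Q$ under $\pi^{(N)}$, taken in the open slab of
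Lemma~\ref{l:red}. The cutoffs are inactive on $\mathcal U$, and
$\mathcal R(\mathcal U)\subset\mathcal U$. This proves statement (1) of
Theorem~\ref{t:main}.

For statement (2), take $\pi=\pi^{(N)}$, identifying $Q$ with its graph.
Exponential convergence follows from Lemma~\ref{l:red}(b) and (c). On a surface
transverse to the fibers, $\pi$ is a local diffeomorphism. Hence almost every
$\varphi$ in the surface projects to a point that is typical in the sense of
\textbf{(SA1)} and \textbf{(SA2)}. The orbits of $\varphi$ and $\pi\varphi$
converge to each other, and the return time is Lipschitz and bounded away from
$0$ and $\infty$. So the two solutions have the same time averages.

The identity $\pi\mathcal R^n=T_{a,N}^n\pi$ shows that
$\|DT_{a,N}^n(\pi\varphi)\|\leqs C\|D\mathcal R^n(\varphi)\|$. The operator
$D\mathcal R^n(\varphi)$ is $DS_t(\varphi)$, at the $n$th return time, followed
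by the projection onto the tangent space of $\Sigma$ along the flow. This
projection is uniformly bounded by transversality. Hence the Lyapunov exponent
of $\varphi$ is positive.

Finally, an SRB measure has positive entropy by Pesin's formula~\cite{LS}. By
Katok's theorem~\cite{Kat}, a $C^2$ surface diffeomorphism with positive entropy
has a horseshoe. Applied to $T_{a,N}$, this gives statement (3) and completes
the proof of Theorem~\ref{t:main}. \qed

\end{document}
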